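\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\bbox}{\hfill\rule{4pt}{8pt}\bigbreak}
\newcommand{\claim}[2]{\medskip\noindent(#1) {\em #2}\medskip}

\title{Hole lengths in graphs with large chromatic number:\\ holes at every scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A {\em hole} is an induced cycle with at least four vertices. We prove that for all $\alpha>0$ there exists $\beta>0$ such that every graph with bounded clique number and sufficiently large chromatic number has, for some large $m$, a hole of length between $x$ and $x^{1+\alpha}$ for every $x$ from $m$ to $\exp(m^\beta)$. This range is best possible apart from the value of $\beta$. We also construct sets of integers, with no small members and at most $n^{\varepsilon}$ members up to $n$, that contain a hole length of every such graph.
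\end{abstract}

\section{Introduction}

Graphs are simple, and finite except for the covering graphs of section 4. A {\em hole} is an induced cycle with at least four vertices. We write $\chi(G)$ and $\omega(G)$ for the chromatic number and clique number of $G$, and $[x,y]$ for the set of integers $i$ with $x\le i\le y$.

If $\omega(G)$ is small and $\chi(G)$ is very large, where must the hole lengths of $G$ lie? Work on conjectures of Gy\'arf\'as~\cite{gyarfas} has shown that $G$ has:
\begin{itemize}
\item an odd hole~\cite{I}, a long hole~\cite{III}, and a long odd hole~\cite{VIII};
\item holes of all lengths modulo any given integer, and two long holes of consecutive lengths~\cite{X}; and
\item holes of any given number of consecutive lengths, if $G$ is triangle-free~\cite{IV}.
\end{itemize}
Scott and Seymour~\cite{IV} call a set $F$ of integers {\em constricting} if for every $\kappa$, the graphs with clique number at most $\kappa$ and no hole with length in $F$ have bounded chromatic number. They asked which sets are constricting, and in particular whether a constricting set can have density zero.

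The theorems above do not apply to any set with unbounded gaps, because they give no control over how long the holes are. They leave open the possibility that the hole lengths of $G$ are confined to a few short intervals, arbitrarily far apart. One restriction on constricting sets comes from a theorem of Erd\H{o}s~\cite{erdos}:

\begin{thm}\label{girth}
For every $k$ there exists $K$ such that for all $g\ge3$, some graph with at most $K^g$ vertices has girth more than $g$ and chromatic number more than $k$.
\end{thm}

Thus all the hole lengths might lie in $[g,K^g]$. Our first result says that they always occupy every scale in a range of roughly this size.

\begin{thm}\label{scales}
Let $0<\alpha\le1$ and $\beta=\alpha^2/20$. For all $\kappa,m_0$ there exists $c$ with the following property. If $\omega(G)\le\kappa$ and $\chi(G)>c$, then there exists $m\ge m_0$ such that for every $x\in[m,\exp(m^\beta)]$, $G$ has a hole with length in $[x,x^{1+\alpha}]$.
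\end{thm}

By \ref{girth}, this is false with $\beta>1+\alpha$. For sets made of long intervals, we obtain an answer to the question of Scott and Seymour, up to the value of an exponent:

\begin{thm}\label{intervals}
Let $x_1<x_2<\cdots$ be positive integers, and let $F$ be the union of the intervals $[x_i,x_i^2]$.
\begin{itemize}
\item If $x_{i+1}\le\exp(x_i^{1/20})$ for all sufficiently large $i$, then $F$ is constricting.
\item If $x_{i+1}\ge\exp(x_i^{3})$ for infinitely many $i$, then $F$ is not constricting.
\end{itemize}
\end{thm}

We also answer their question about density, in a strong form:

\begin{thm}\label{sparse}
For all $\varepsilon>0$ and $m_0$ there is a constricting set $F$, with no member less than $m_0$, such that $|F\cap[1,n]|\le n^\varepsilon$ for all sufficiently large $n$.
\end{thm}

The absence of small members matters. A graph with bounded clique number and no hole of length four has no large complete bipartite subgraph, and then methods for sparse graphs apply (see~\cite{KO}). We have to allow every kind of short hole.

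These three results come from one theorem. Let $0<\alpha\le1$. A positive integer $x$ is an {\em $\alpha$-scale} of $F$ if, with $M=\lfloor x^\alpha\rfloor$, each of the intervals
$$[x,2x],\ [2x,3x],\ \ldots,\ [(M-1)x,Mx]$$
contains $M$ consecutive integers that belong to $F$. For instance, this holds if $[x,x^{1+\alpha}]\subseteq F$. For an integer $\ell$, we say $F$ is {\em $(\alpha,\ell)$-rich} if
\begin{itemize}
\item $[\ell,\ell^{1+\alpha}]\subseteq F$; and
\item for every real $t\ge\ell$, $F$ has an $\alpha$-scale in $[t,\exp(t^\beta)]$, where $\beta=\alpha^2/20$.
\end{itemize}
A {\em $(k,\rho)$-colouring} of $G$ assigns one of $k$ colours to each vertex, not necessarily properly, so that any two vertices in the same monochromatic component have distance at most $\rho$ in $G$. Here is our main theorem. Its first assertion needs no bound on the clique number.

\begin{thm}\label{main}
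For $0<\alpha\le1$ there exists $\ell_0$ with the following property. Let $\ell\ge\ell_0$ and let $F$ be $(\alpha,\ell)$-rich. Then every graph with no hole with length in $F$ has a $(16,3\ell+8)$-colouring; and $F$ is constricting.
\end{thm}

For cycles that need not be induced, Verstra\"ete~\cite{V} found a set of density zero that is unavoidable in graphs of large average degree, and Liu and Montgomery~\cite{LM} showed that such graphs have cycles of all even lengths in an almost exponential range. Their methods do not give holes, since complete bipartite graphs have no long holes. Colourings like those in \ref{main} are the basic objects of asymptotic dimension~\cite{asdim}, and have recently been found for graphs excluding certain induced minors~\cite{HIMW}. That does not help here: if $F$ is as sparse as \ref{main} allows, every graph has a subdivision with no hole length in $F$.

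We fall short of a full characterization. Our method locates hole lengths only up to a small error, and it needs $F$ to contain one long interval. So we do not decide whether the primes are constricting, nor the question from~\cite{IV} about sets whose gaps tend to infinity.

\section{Wanderers and control}

Two sets of vertices {\em touch} if they intersect or some edge joins them, and otherwise they are {\em anticomplete}. We treat a vertex as a set of size one. A set is {\em connected} if it is nonempty and induces a connected subgraph.

An {\em $(L,\varepsilon)$-wanderer} in $G$ is a Markov chain with a finite nonempty set of states, together with a connected set $X(s)$ of at most $L$ vertices for each state $s$, such that:
\begin{itemize}
\item if the chain can move from $s$ to $s'$, then $X(s)$ touches $X(s')$; and
\item for every vertex $v$ and every initial state $s_0$, the probability that $v$ touches $X(s_2)$ is at most $\varepsilon$, where $s_i$ is the state after $i$ steps.
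\end{itemize}
It follows that for all $n\ge2$, a fixed set $W$ touches $X(s_n)$ with probability at most $|W|\varepsilon$. Also $\varepsilon\ge1/|V(G)|$, since $X(s_2)$ is nonempty.

The proof of \ref{main} has two parts. One long interval of missing hole lengths gives either the colouring or a wanderer; and each $\alpha$-scale of missing lengths turns a wanderer into a much better one. More exactly, we shall prove the following two statements.

\begin{thm}\label{start}
There is an integer $C\ge1$ with the following property. Let $\ell\ge4$ and $\Lambda\ge10C\ell$ be integers, let $n=\lfloor\Lambda/(C\ell)\rfloor$, and let $G$ have no hole with length in $[\ell,\Lambda]$. Then either $G$ has a $(16,3\ell+8)$-colouring, or some induced subgraph of $G$ has a $(\Lambda,2^{-n})$-wanderer.
\end{thm}

\begin{thm}\label{improve}
Let $L,M,x$ be positive integers with $x\ge100L$, and let $T=Mx$. Suppose that for $1\le j<M$, the interval $[jx,(j+1)x]$ contains $20L$ consecutive integers none of which is the length of a hole of $G$. If $G$ has an $(L,T^{-12})$-wanderer, then it has a $(T^2,2^{-M/8})$-wanderer.
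\end{thm}

We need one earlier result about holes. Let $\chi^\rho(G)$ be the largest chromatic number of a subgraph induced on a ball of radius $\rho$. For a non-decreasing function $\phi$, a graph $G$ is {\em $(\rho,\phi)$-controlled} if $\chi(H)\le\phi(\chi^\rho(H))$ for every induced subgraph $H$. Scott and Seymour~\cite[1.10]{X} proved:

\begin{thm}\label{control}
Let $\rho\ge3$ and $f\ge8\rho^2+6\rho$ be integers, and let $\phi$ be non-decreasing. For all $\kappa$ there exists $c$ such that every $(\rho,\phi)$-controlled graph $G$ with $\omega(G)\le\kappa$ and $\chi(G)>c$ has a hole of length $f$.
\end{thm}

Let us deduce the results of the introduction.

\bigskip
\noindent{\bf Proof of \ref{main}, assuming \ref{start} and \ref{improve}.}\ \
The inequalities below hold when $\ell_0$ is sufficiently large in terms of $\alpha$. Suppose that $G$ has no hole with length in $F$ and no $(16,3\ell+8)$-colouring. By \ref{start} with $\Lambda=\lfloor\ell^{1+\alpha}\rfloor$, some induced subgraph $H$ has an $(L,\exp(-L^{\alpha/5}))$-wanderer with $L=\ell^2$.

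We claim that if $H$ has such a wanderer for some integer $L\ge\ell^2$, then it has one for a larger value of $L$. Let $t=L^{2/\alpha}$, let $x\in[t,\exp(t^\beta)]$ be an $\alpha$-scale of $F$, and let $M=\lfloor x^\alpha\rfloor$. Then $x\ge M\ge L^2\ge100L$, and
$$(Mx)^{12}\le x^{24}\le\exp(24L^{\alpha/10})\le\exp(L^{\alpha/5}).$$
By \ref{improve}, $H$ has an $(x^4,2^{-M/8})$-wanderer. Since $2^{-M/8}\le\exp(-(x^4)^{\alpha/5})$, this proves the claim. But then $H$ has wanderers with $\varepsilon$ arbitrarily small, which is impossible. This proves the first assertion.

Applying it to every induced subgraph, we see that each graph with no hole with length in $F$ is $(3\ell+8,\phi)$-controlled, where $\phi(k)=16k$. Since $F$ is infinite, \ref{control} implies that $F$ is constricting. This proves \ref{main}.~\bbox

\noindent{\bf Proof of \ref{scales}.}\ \
We may assume that $m_0\ge\ell_0$ is large. Suppose that $\omega(G)\le\kappa$ and no $m$ as in the theorem exists, and let $F$ be the set of positive integers that are not hole lengths of $G$. For every $t\ge m_0$ there exists $x\in[t,\exp(t^\beta)]$ with $[x,x^{1+\alpha}]\subseteq F$. Hence $F$ is $(\alpha,\ell)$-rich for some $\ell\in[m_0,\exp(m_0^\beta)]$. By \ref{main}, $G$ is $(\rho,\phi)$-controlled, where $\rho=\lceil3\exp(m_0^\beta)\rceil+8$ and $\phi(k)=16k$. With $t=8\rho^2+6\rho$, some $f\in[t,\exp(t^\beta)]$ belongs to $F$. There are only finitely many possibilities for $f$, so \ref{control} bounds $\chi(G)$ in terms of $\alpha,\kappa,m_0$. This proves \ref{scales}.~\bbox

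\noindent{\bf Proof of \ref{intervals} and \ref{sparse}.}\ \
In the first case of \ref{intervals}, $F$ is $(1,x_i)$-rich for all large $i$. In the second case, apply \ref{girth} with $g=x_i^2$, where $i$ is such that $K^g<x_{i+1}$.

For \ref{sparse}, let $\alpha=\min(1,\varepsilon/3)$ and let $\ell\ge m_0$ be large. Let $F$ consist of $[\ell,\ell^2]$ and, for each $x\in\{\ell,\ell^2,\ell^4,\ell^8,\ldots\}$, the integers $jx+k$ with $1\le j\le x^\alpha$ and $0\le k\le x^\alpha$. Then $F$ is $(\alpha,\ell)$-rich and $|F\cap[1,n]|=O(n^{2\alpha})$. This proves both statements.~\bbox

We prove \ref{improve} in the next section. Its comparison of two random walks with the same ends is in the spirit of Janzer's counting of non-degenerate cycles~\cite{janzer}; random walks are also used to find induced subgraphs in~\cite{BB}. The remaining sections prove \ref{start}. They use a covering graph that retains only the short cycles, as in~\cite{DJKK,AKK}, and standard ideas about hyperbolic spaces from~\cite{gromov}, in particular the contraction of the Rips complex.

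\section{Improving a wanderer}

The idea is as follows. Two walks from the same state to the same vertex, of suitable length, would make a hole of a missing length unless they meet on the way. Each meeting is unlikely, and so it is very unlikely that a long walk ends at any given vertex.

\bigskip
\noindent{\bf Proof of \ref{improve}.}\ \
Take an $(L,T^{-12})$-wanderer in $G$, and note that $T\ge100L$. A {\em walk} is a sequence $s_0,\ldots,s_n$ of states in which every step has positive probability; its {\em pieces} are the sets $X_i=X(s_i)$. It is {\em good} if for all $i,j$ with $j\ge i+2$:
\begin{itemize}
\item $X_i$ is anticomplete to $X_j$; and
\item if $s'$ is obtained from $s_i$ by one random step, then $X(s')$ touches $X_j$ with probability at most $T^{-6}$.
\end{itemize}
Every segment of a good walk is good.

\claim{1}{From every state, the random walk with $2T$ steps is good with probability at least $15/16$.}

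Fix $i,j$. The first condition fails with probability at most $LT^{-12}$. The probability in the second condition has expectation at most $LT^{-12}$, since $s'$ and $s_j$ are independent given $s_i$. So by Markov's inequality the second condition fails with probability at most $LT^{-6}$. There are at most $2T^2$ pairs $i,j$, and this proves (1).

\bigskip
For a good walk and $i\le j$, let $\sigma(i,j)$ be the distance between $X_i$ and $X_j$ in the subgraph induced on $X_i\cup\cdots\cup X_j$. Each piece separates the earlier pieces from the later ones. Hence $\sigma(i,j)\ge j-i-1$, and $\sigma(i,j)$ does not decrease when the interval $[i,j]$ is enlarged. Since pieces are connected,
$$\sigma(i,k)\le\sigma(i,j)+\sigma(j,k)+L\qquad(i\le j\le k).$$
In particular, extending $[i,j]$ by one at either end increases $\sigma$ by at most $2L$. Define
$$\psi(\lambda)=T^{-6}\,2^{-\lambda/(4x)-1/2}.$$

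\claim{2}{Let $2\le n\le2T$, let $\lambda\le T/2$ be an integer, and let $v$ be a vertex. From every state, the probability that the walk with $n$ steps is good, has $\sigma(0,n)\ge\lambda$, and has $X_n$ touching $v$, is at most $\psi(\lambda)$.}

We use induction on $n$. If $\lambda\le2x$ the claim holds because $T^{-12}\le\psi(\lambda)$, so we assume $\lambda>2x$. We may then assume $n\ge100$, since $\sigma(0,n)\le2Ln$. The interval $[2\lambda-2x,2\lambda]$ includes $[jx,(j+1)x]$ for some $j$ with $1\le j<M$. Hence there is an integer $g$ with
$$\lambda-x\le g\le\lambda-9L$$
such that no hole has length in $[2g,2g+11L]$.

We first bound the probability of meeting a set on the way. Let $m\le n$ and $2\le j\le m-2$, and let $W\subseteq V(G)$. From every state,
\begin{equation*}
\Pr\big(s_0,\ldots,s_m\text{ is good, }\sigma(0,m)\ge\lambda-x,\ W\text{ touches }X_j,\ v\text{ touches }X_m\big)
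\le|W|T^{-5}\psi(\lambda).\tag{$*$}
\end{equation*}
To see this, let $\mu=\min(\sigma(0,j),\lambda)$; then $\sigma(j,m)\ge\lambda-x-L-\mu$. By the inductive hypothesis and the Markov property, each value of $\mu$ contributes at most
$$|W|\,\psi(\mu)\,\psi(\lambda-x-L-\mu)\le|W|T^{-6}\psi(\lambda),$$
and there are at most $T$ values.

Next, fix a state $s$ and $m\le n$. Let $E$ be the set of good walks from $s$ with $m$ steps such that $g\le\sigma(1,m-1)\le g+2L$, and $v$ touches $X_m$ but none of $X_0,\ldots,X_{m-2}$. Let $r$ be the probability of $E$. We claim that $r\le T^{-2}\psi(\lambda)$. We may assume $E\ne\emptyset$, and so $m\ge50$.

Take two walks in $E$, with pieces $X_0,\ldots,X_m$ and $Y_0,\ldots,Y_m$, where $X_0=Y_0$. Say the first {\em runs into} the second if either $X_j$ touches $Y_1\cup\cdots\cup Y_m$ for some $j\in[2,m-2]$, or $X_1$ touches $Y_2\cup\cdots\cup Y_m$. Suppose that neither runs into the other. Then
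$$A=X_0\cup X_1\cup Y_1\quad\text{and}\quad B=X_{m-1}\cup X_m\cup Y_{m-1}\cup Y_m\cup\{v\}$$
are connected and anticomplete. Let $P$ be the interior of a shortest path from $X_1$ to $X_{m-1}$ within $X_1\cup\cdots\cup X_{m-1}$, and define $Q$ similarly for the second walk. Then $P,Q$ are anticomplete induced paths, each with between $g-1$ and $g+2L-1$ vertices. In each of them only the first vertex touches $A$, and only the last touches $B$. Join their first vertices by a shortest path with interior in $A$, and their last vertices by a shortest path with interior in $B$. Since $|A|+|B|\le7L+1$, we obtain a hole with length in $[2g,2g+11L]$, a contradiction.

Thus, of any two walks in $E$, one runs into the other. Fix the second walk. By $(*)$, the probability that a random walk is in $E$ and runs into it in the first way is at most $2T\cdot2TL\cdot T^{-5}\psi(\lambda)$. Since the fixed walk is good, $X_1$ touches $Y_2\cup\cdots\cup Y_m$ with probability at most $2T\cdot T^{-6}$. Given the first step, the walk is in $E$ with probability at most $\psi(\lambda-x)\le2\psi(\lambda)$, by the inductive hypothesis. Consequently
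$$r^2\le2r\,(4LT^{-3}+4T^{-5})\,\psi(\lambda),$$
and so $r\le T^{-2}\psi(\lambda)$ as claimed.

Now consider a walk as in (2). By $(*)$, those in which $v$ touches one of $X_2,\ldots,X_{n-2}$ have total probability at most $2T^{-4}\psi(\lambda)$. For any other, choose $i$ maximum with $\sigma(i+1,n-1)\ge g$. Then $i\ge2$, since $\sigma(3,n-1)\ge\lambda-8L\ge g$; and $\sigma(i+1,n-1)\le g+2L$. So $s_i,\ldots,s_n$ belongs to the set $E$ defined with $s=s_i$ and $m=n-i$. Summing over $i$, the probability in (2) is at most $(2T^{-4}+2T^{-1})\psi(\lambda)\le\psi(\lambda)$. This proves (2).

\bigskip
Say a walk with $T$ steps is {\em safe} if continuing it at random for $T$ more steps gives a good walk with probability at least $3/4$. By (1), from every state the walk with $T$ steps is safe with probability at least $3/4$.

The states of the new wanderer are the safe walks, and the set assigned to a safe walk is $X_1\cup\cdots\cup X_T$. This is connected, and has size at most $T^2$. From a safe walk $P$, we move to a random walk $P'$ of $T$ steps starting at the last state of $P$, conditioned on $P'$ being safe and the concatenation $PP'$ being good. The event on which we condition has probability at least $1/2$.

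Two steps of the new chain therefore give a good walk of $2T$ steps, and each such walk has at most four times its original probability. In a good walk, $\sigma(0,n)\ge T$ for all $n>T$. So by (2), a given vertex touches $X_{T+1}\cup\cdots\cup X_{2T}$ with probability at most
$4T\psi(\lfloor T/2\rfloor)\le2^{-M/8}$. This proves \ref{improve}.~\bbox

\section{Unrolling a graph}

We turn to \ref{start}. A {\em geodesic} is a shortest path between its ends. In a connected graph with distance function $d$, let
$$(x|y)_w=\tfrac12\big(d(w,x)+d(w,y)-d(x,y)\big).$$
Thus $d(w,x)-d(x,y)\le(x|y)_w\le d(w,x)$. The graph is {\em $\delta$-hyperbolic} if for all vertices $w,x,y,z$,
$$(x|y)_w\ge\min\big((x|z)_w,(z|y)_w\big)-\delta.$$
An equivalent form is the {\em four-point inequality}
$$d(w,x)+d(y,z)\le\max\big(d(w,y)+d(x,z),\ d(w,z)+d(x,y)\big)+2\delta.$$
When a root $w$ has been fixed, we call $|x|=d(w,x)$ the {\em height} of $x$, and write $x\cdot y$ for $(x|y)_w$.

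A geodesic triangle is {\em $\ell$-slim} if every vertex of each side has distance at most $\ell$ from the union of the other two sides. We need Gromov's local-to-global theorem~\cite{gromov}; a full proof is given in~\cite[Theorem A.1]{coulon}. (There the local hypothesis is the four-point inequality in balls, which follows from slimness by the usual argument.)

\begin{thm}\label{CH}
There is an integer $C_0\ge1$ with the following property. Let $\ell\ge1$, and let $G$ be a connected graph, possibly infinite, whose fundamental group is normally generated by cycles of length at most $\ell$. If every geodesic triangle of perimeter at most $C_0\ell$ is $\ell$-slim, then $G$ is $C_0\ell$-hyperbolic.
\end{thm}

We shall prove \ref{start} with $C=10^6C_0$. For the rest of the paper, fix $\ell,\Lambda,n$ as in \ref{start}, and let $\delta=C_0\ell$. Thus $\Lambda\ge10^7\delta$ and $n=\lfloor\Lambda/(10^6\delta)\rfloor$. A graph is {\em gapped} if it has no hole with length in $[\ell,\Lambda]$.

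\begin{thm}\label{near}
In a gapped graph, let $P$ be an induced path and $W$ a connected set touching both ends of $P$, with $|V(P)|+|W|\le\Lambda$. Then among any $\ell$ consecutive vertices of $P$, one touches $W$.
\end{thm}
\Proof
If not, take a maximal subpath of $P$ anticomplete to $W$ with at least $\ell$ vertices. The two vertices of $P$ next to it are not in $W$, and have neighbours in $W$. Joining them by a shortest path with interior in $W$ gives a hole with length in $[\ell,\Lambda]$. This proves \ref{near}.~\bbox

Let $G$ be connected and gapped. Attach a disc to each cycle of length at most $\Lambda$, and let $\tilde G$ be the $1$-skeleton of the universal cover of the resulting complex. Let $\pi:\tilde G\to G$ be the covering map. Every closed walk of $G$ of length at most $\Lambda$ lifts to a closed walk of $\tilde G$.

\begin{thm}\label{cover}
With notation as above:
\begin{itemize}
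\item if $d(u,v)\le\Lambda/2$ in $\tilde G$, then $d(\pi u,\pi v)=d(u,v)$;
\item every subset of $V(G)$ with diameter at most $\Lambda/3$ has an isometric lift to $\tilde G$; and
\item $\tilde G$ is gapped and $\delta$-hyperbolic.
\end{itemize}
\end{thm}
\Proof
For the first statement, project a geodesic from $u$ to $v$, and close it up with a geodesic of $G$. This closed walk lifts to a closed walk, so $d(u,v)\le d(\pi u,\pi v)$; and $\pi$ never increases distances. For the second, lift the vertices of the set along geodesics from one of them, and use that triangles of perimeter at most $\Lambda$ lift to triangles.

By the first statement, a hole of $\tilde G$ of length at most $\Lambda$ projects to a hole of the same length, so $\tilde G$ is gapped. Its fundamental group is normally generated by cycles of length at most $\Lambda$. Each of these with length at least $\ell$ has a chord, and so cycles of length less than $\ell$ suffice. By \ref{near}, geodesic triangles of perimeter at most $\Lambda-2$ are $\ell$-slim. Now \ref{CH} applies. This proves \ref{cover}.~\bbox

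We also need that errors do not accumulate as we move away from the root.

\begin{thm}\label{chain}
In a $\delta$-hyperbolic graph with a root, let $c\ge0$, and let $x_0,\ldots,x_k$ satisfy $x_i\cdot x_{i+1}\ge|x_i|-c$ and $|x_{i+1}|\ge|x_i|+\delta$ for $0\le i<k$. Then $x_0\cdot x_k\ge|x_0|-c-\delta$.
\end{thm}
\Proof
We may assume $k\ge2$. By induction, $x_1\cdot x_k\ge|x_1|-c-\delta\ge|x_0|-c$, and the result follows from hyperbolicity. This proves \ref{chain}.~\bbox

\section{Finding a wanderer}

Let $G$ be connected and gapped. A connected set $Y\subseteq V(G)$ {\em lifts} if $\pi$ maps some induced subgraph of $\tilde G$ isomorphically onto $G[Y]$. In this section we prove:

\begin{thm}\label{lift}
Let $G$ be connected and gapped. Then either $G$ has a $(\Lambda,2^{-n})$-wanderer, or $V(G)$ can be coloured with two colours so that every monochromatic component lifts.
\end{thm}

We shall take a minimal obstruction to the colouring and pull it tight. It will have no dead ends and no long unbranched stretches, so it branches exponentially.

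\bigskip
\Proof
Let $a=100\delta$. Two distinct vertices are {\em close} if their distance is at most $a$. A {\em loop} is a cyclic sequence of vertices of $G$ in which consecutive terms are equal or close. Joining consecutive terms by geodesics gives a closed walk, and the loop is {\em trivial} if this lifts to a closed walk of $\tilde G$. By \ref{cover}, a loop within a set of diameter at most $\Lambda/3$ is trivial. Also, triviality is unchanged if we replace a segment of a loop by another with the same ends, provided that both segments lie within one such set.

Say $S\subseteq V(G)$ is {\em tame} if it can be coloured with two colours so that every monochromatic loop in $S$ is trivial. If $V(G)$ is tame then the second outcome holds, so we assume not. Choose $S\subseteq V(G)$, not tame, such that
\begin{itemize}
\item $|S|$ is minimum;
\item subject to this, $S$ has as many close pairs as possible; and
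\item subject to this, the sum of $|V(G)|^{d(x,y)}$ over the close pairs $\{x,y\}\subseteq S$ is minimum.
\end{itemize}

\claim{1}{For each $x\in S$ there exist $y,y'\in S$, both at distance between $45\delta$ and $a$ from $x$, with $(y|y')_x\le3\delta$.}

Let $Y$ be the set of vertices in $S$ close to $x$. Then $Y\ne\emptyset$, since $S\setminus\{x\}$ is tame and $S$ is not. Let $r$ be the maximum of $d(x,y)$ over $y\in Y$.

Suppose that some vertex $x'\ne x$ has distance at most $a$ from every member of $Y$. Then $S'=(S\setminus\{x\})\cup\{x'\}$ is not tame. Indeed, given a colouring of $S'$, we can give $x$ the colour of $x'$; and replacing $x$ by $x'$ turns each monochromatic loop in $S$ into one in $S'$, without affecting triviality. So $x'\notin S$, by the first condition on $S$. By the other two conditions, some member of $Y$ has distance at least $r$ from $x'$.

Since no member of $Y$ can serve as $x'$, it follows that $r>a/2$. Moreover, no vertex has distance less than $r$ from every member of $Y$. Lift $Y$ isometrically, and choose $y,y'\in Y$ at maximum distance, $D$ say. By the four-point inequality, a middle vertex of a geodesic between them has distance at most $\lceil D/2\rceil+2\delta$ from every member of $Y$. Hence $D\ge2r-5\delta$, and $y,y'$ are as required. This proves (1).

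\bigskip
Let $\tilde S=\pi^{-1}(S)$. In (2)--(4) the root $w$ is an arbitrary vertex of $\tilde G$.

\claim{2}{For all $x\in\tilde S$ and $h>|x|$, there exists $y\in\tilde S$ with $h\le|y|\le h+a$ and $x\cdot y\ge|x|-5\delta$.}

Lift the vertices $y,y'$ given by (1). By hyperbolicity, one of them, say $y$, satisfies $(w|y)_x\le4\delta$. Then
$$x\cdot y=|x|-(w|y)_x\ge|x|-4\delta,\qquad |y|=|x|+d(x,y)-2(w|y)_x,$$
and so $|x|+\delta\le|y|\le|x|+a$. Repeat this until the height is at least $h$, and apply \ref{chain}. This proves (2).

\claim{3}{For all $x\in\tilde S$ and $h\ge|x|+100a$, there exist $y,y'\in\tilde S$ with heights in $[h,h+a]$, such that $x\cdot y,\ x\cdot y'\ge|x|-8\delta$ and $y\cdot y'\le h-10a$.}

Suppose not. Let $y$ be as in (2), and let $b=|x|$. Let $Z$ be the set of all $z\in\tilde S$ with $b+20a\le|z|\le b+80a$ and $x\cdot z\ge b-7\delta$. By (2), $Z$ has a vertex in every interval of heights of length $a$ in this range.

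Let $z\in Z$, and let $z'$ be given by (2) applied to $z$ and $h$. Then $x\cdot z'\ge b-8\delta$, and so $y\cdot z'>h-10a\ge|z|$ by our supposition. Hence $z\cdot y\ge|z|-6\delta$, and consequently $x\cdot z\ge b-6\delta$. We deduce that:
\begin{itemize}
\item if $z_1,z_2\in Z$ and $|z_1|\le|z_2|$, then $z_1\cdot z_2\ge|z_1|-7\delta$, and so $d(z_1,z_2)\le|z_2|-|z_1|+14\delta$; and
\item every vertex of $\tilde S$ that is close to a member of $Z$, and has height in $[b+20a,b+80a]$, belongs to $Z$.
\end{itemize}
In particular $Z$ has diameter at most $61a$, and we identify it with its image in $S$.

Choose $p,q\in Z$ with $|p|\in[b+30a,b+31a]$ and $|q|\in[b+60a,b+61a]$. Let $I$ be the set of $z\in Z$ with $|p|+a/2<|z|<|q|-a/2$. Then $I\ne\emptyset$, so $S\setminus I$ has a colouring showing that it is tame. Partition $I$ into sets $I_p,I_0,I_q$ as follows. Let $I_q$ consist of its vertices of height at least $b+50a$. If $p,q$ have the same colour, let $I_0$ consist of those with height strictly between $b+40a$ and $b+50a$, and otherwise let $I_0=\emptyset$. Let $I_p$ be the remainder. Give $I_p$ the colour of $p$, give $I_q$ the colour of $q$, and give $I_0$ the colour not used by $p$.

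Close vertices in different parts of $I$ now have different colours, and no vertex of $S\setminus I$ is close to a member of $I_0$. A vertex of $S\setminus I$ close to a member of $I_p$ belongs to $Z$ and has height within $a/2$ of $|p|$; so it is equal or close to $p$. The same holds for $I_q$ and $q$.

Take a monochromatic loop in $S$. If it lies within $I$ it is trivial. Otherwise it avoids $I_0$. Replacing each term in $I_p$ by $p$, and each term in $I_q$ by $q$, gives a monochromatic loop in $S\setminus I$, and does not affect triviality. So the loop is trivial. Thus $S$ is tame, a contradiction. This proves (3).

\bigskip
Let $R=101an$.

\claim{4}{For each $x\in\tilde S$ there are $2^n$ vertices $y\in\tilde S$, with heights in $[|x|+R,|x|+R+a]$ and with $x\cdot y\ge|x|-9\delta$, such that every two of them, $y,y'$ say, satisfy $y\cdot y'\le|x|+R-10a$.}

Let $h_i=|x|+101ai$. Starting from $x$, apply (3) with $h=h_1,\ldots,h_n$ in turn, giving each vertex two children. By \ref{chain}, every vertex $y$ produced satisfies $x\cdot y\ge|x|-9\delta$. We claim that any two vertices of generation $i$ have product at most $h_i-10a$. For siblings this holds by (3). If $y_1,y_2$ in generation $i$ satisfy it, and have children $y_1',y_2'$ respectively, then
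$$h_i-10a\ge y_1\cdot y_2\ge\min(h_i-8\delta,\ y_1'\cdot y_2')-2\delta,$$
and so $y_1'\cdot y_2'\le h_i-10a+2\delta\le h_{i+1}-10a$. This proves (4).

\bigskip
Let $D=R+2a$; then $4D\le\Lambda/3$. The states of our wanderer are the pairs $(u,x)$ of vertices in $S$ with $d(u,x)\le D$, and $X(u,x)$ is the vertex set of a geodesic between them. Given a state $(u,x)$, lift it isometrically and apply (4) with root $u$. Each of the vertices $y$ satisfies $|y|-|x|\le d(x,y)\le|y|-|x|+18\delta$. Projecting to $G$, we obtain $2^n$ vertices $y\in S$ such that
$$R\le d(x,y)\le D,\qquad (x|y)_u\ge d(u,x)-9\delta,$$
and $(y|y')_x\le R-9a$ for every two of them. The chain moves from $(u,x)$ to $(x,y)$, where $y$ is one of these vertices chosen uniformly at random.

Suppose that two steps from $(u,x)$ can lead to $(y_1,z_1)$ and to $(y_2,z_2)$, where $y_1\ne y_2$, and that some vertex touches both the corresponding sets. Then there exist $v_j\in X(y_j,z_j)$ for $j=1,2$ with $d(v_1,v_2)\le2$. Since $v_j$ lies on a geodesic between $y_j,z_j$,
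$$d(x,v_j)\ge(y_j|v_j)_x\ge(y_j|z_j)_x\ge R-9\delta.$$
Hence $(v_1|v_2)_x\ge R-9\delta-1$. All these vertices are within distance $2D$ of $x$, and so lift isometrically. By hyperbolicity $(y_1|y_2)_x\ge R-11\delta-1>R-9a$, a contradiction.

So a given vertex can touch the set reached after two steps for at most one of the $2^n$ choices of the first step. We have found a $(\Lambda,2^{-n})$-wanderer. This proves \ref{lift}.~\bbox

\section{Two levellings}

It remains to colour the sets that lift. This is not immediate, because a level in a hyperbolic graph can have large diameter. We shall apply \ref{lift} a second time, inside the level, and then use the following lemma.

\begin{thm}\label{nerve}
Let $H$ be connected and gapped, and let $\mathcal B$ be a family of sets with union $V(H)$. Suppose that for all $B,B'\in\mathcal B$ (possibly equal), and every geodesic $P$ of length at most $40\delta$ with one end in $B$ and the other in $B'$, any $\ell$ consecutive vertices of $P$ include a member of $B\cup B'$. Then $V(\tilde H)$ can be coloured with two colours so that the following holds. If $u,v$ are in the same monochromatic component, there exist $B_0,\ldots,B_3\in\mathcal B$ with $\pi u\in B_0$ and $\pi v\in B_3$, such that $B_{i-1},B_i$ have distance at most $\ell$ in $H$ for $i=1,2,3$.
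\end{thm}
\Proof
For each $B\in\mathcal B$, partition $\pi^{-1}(B)$ into the classes of the equivalence relation generated by having distance at most $40\delta$. Call these classes {\em cells}. By \ref{cover}, the hypothesis about $\mathcal B$ also holds for the cells in $\tilde H$. Consequently two cells at distance at most $40\delta$ have distance at most $\ell$; and any two vertices of a cell are linked within the cell by steps of length at most $\ell$. Let $J$ be the graph whose vertices are the cells, two being adjacent if they have distance at most $\ell$. Then $J$ is connected.

\claim{1}{$J$ has no hole.}

Suppose that $A_1,\ldots,A_m$ form a hole of $J$ in order, and read subscripts modulo $m$. A {\em tour} is a cyclic sequence of pairs $(v,i)$ with $v\in A_i$, in which consecutive vertices have distance at most $20\delta$. Vertices at distance at most $40\delta$ have equal or consecutive subscripts, so each tour winds around the hole some integer number of times. There is a tour that winds once. Fix a root in $\tilde H$, and choose such a tour with the sum of $|v|+1$ over its terms minimum.

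Let $x$ be a vertex of the tour with maximum height, and let $y,z$ be the vertices before and after it. By the four-point inequality, $d(y,z)\le22\delta$. So the three subscripts are pairwise equal or consecutive; and since $m\ge4$, they take at most two values. If $d(y,z)\le20\delta$ we can delete $x$, contrary to the choice of the tour. Otherwise, let $c$ be a middle vertex of a geodesic between $y,z$. The four-point inequality gives
$$|c|\le|x|-\lfloor d(y,z)/2\rfloor+2\delta\le|x|-8\delta.$$
Some vertex $x'$ within distance $\ell\le\delta$ of $c$ belongs to the cell of $y$ or to the cell of $z$. Then $|x'|<|x|$, and $x'$ has distance at most $12\delta$ from both $y,z$. Replacing $x$ by $x'$ does not change the winding number, again a contradiction. This proves (1).

\bigskip
Partition $J$ into levels by distance from some fixed cell. For each vertex of $\tilde H$ choose a cell containing it, and colour the vertex with the parity of the level of that cell. The cells chosen for a monochromatic component lie in one component $K$ of one level. If this is not the first level, then the neighbours of $K$ in the previous level are pairwise adjacent. For otherwise two of them would be joined by an induced path through $K$ and by another through earlier levels, contrary to (1). So any two cells of $K$ have distance at most three in $J$. This proves \ref{nerve}.~\bbox

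\noindent{\bf Proof of \ref{start}.}\ \
We may assume that $G$ is connected, and that no induced subgraph of $G$ has a $(\Lambda,2^{-n})$-wanderer. We use four successive colourings with two colours, each applied to the monochromatic components of the one before.

First, by \ref{lift}, colour $G$ so that every monochromatic component lifts. Let $Y$ be one of them, and identify it with a lift in $\tilde G$. Second, fix a root in $\tilde G$, and colour $Y$ by the parity of height. Let $H$ be a monochromatic component. It is isomorphic to an induced subgraph of $G$, and all its vertices have the same height, $r$ say. We may assume that $r>0$. Let $\mathcal B$ consist of the sets of neighbours in $H$ of the vertices of $\tilde G$ with height $r-1$.

\claim{1}{$H$ and $\mathcal B$ satisfy the hypothesis of \ref{nerve}.}

Let $P$ be a geodesic of $H$ of length at most $40\delta$, and let $p,q$ be vertices of height $r-1$ adjacent to its first and last vertex respectively. Then $d(p,q)\le40\delta+2$, and so $p\cdot q\ge r-20\delta-2$. Let $h=\max(0,r-30\delta)$. Follow geodesics from $p,q$ towards the root until we reach vertices $p',q'$ of height $h$. If $h=0$ then $p'=q'$. Otherwise $p'\cdot q'\ge h-2\delta$, so $d(p',q')\le4\delta$, and we join $p',q'$ by a geodesic.

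In both cases we obtain a connected set $W$ of at most $64\delta$ vertices, containing $p,q$, whose other vertices have height at most $r-2$. Since $\tilde G$ is gapped, \ref{near} implies that among any $\ell$ consecutive vertices of $P$, one touches $W$. That vertex is adjacent to $p$ or $q$. This proves (1).

\bigskip
Third, by \ref{lift}, colour $H$ so that every monochromatic component lifts to $\tilde H$. Fourth, lift each of these components and colour it as in \ref{nerve}. Together the four colourings use sixteen colours. Any two vertices in the same monochromatic component are linked by four members of $\mathcal B$, with three gaps of length at most $\ell$. Each member of $\mathcal B$ has a common neighbour in $G$, and so the two vertices have distance at most $3\ell+8$ in $G$. This proves \ref{start}, and completes the proof of \ref{main}.~\bbox

\end{document}
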